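\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\HMbar}{\overline{\text{HM}}}
\newcommand{\HPbar}{\overline{\text{HP}}}
\newcommand{\HFinfty}{\text{HF}^\infty}

\begin{document}

\title[The $U$--module structure of $\HMbar$]{The $U$--module structure on the bar version of monopole Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
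Cristofaro-Gardiner, Pomerleano, Prasad and Zhang showed that the bar version of monopole Floer homology, for a non-torsion spin-c structure and a balanced perturbation, contains a non-zero class fixed by a power of $U$. They asked for a full description of the $U$--module. We give one, for every three-manifold and every coefficient ring. If $2N$ is the divisibility of the first Chern class, then $U^N$ acts as the exponential of a two-form read off from the triple cup product. This yields the exact rank of the group of $U$--cyclic classes, which is at least $N\cdot 3^{(b_1-1)/2}$, and the optimal nilpotency exponent of $U^N-1$ over every ring. With $\Z/2$ coefficients, $U^{2N}$ is always the identity. The same results hold for periodic Floer homology in high degree. On the other hand, our formula contains correction terms, and we show that they cannot be dropped at any prime. This disproves the conjectured isomorphism between $\HFinfty$ and cup homology.
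\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed, connected, oriented three-manifold with first Betti number $b$, let $\frs$ be a spin-c structure on $Y$, and let $R$ be a non-zero commutative ring. The lattice $H^1(Y;\Z)$ carries an integral one-form and an integral three-form,
\[
\xi(a)=\tfrac12\langle a\cup c_1(\frs),[Y]\rangle,\qquad
\mu(a,a',a'')=\langle a\cup a'\cup a'',[Y]\rangle .
\]
When $c_1(\frs)$ is not torsion, the image of $\xi$ is $N\Z$ for some $N\ge1$. In this case Kronheimer--Mrowka \cite[Section 30]{KM} define the bar version $\HMbar_*(Y,\frs,c_b;R)$ of monopole Floer homology with balanced perturbation. It is a relatively $\Z/2N$--graded module over $R[U^{\pm1}]$, where $U$ has degree $-2$. A class $\sigma$ is called \emph{$U$--cyclic} if $U^k\sigma=\sigma$ for some $k\geq1$.

Interest in such classes comes from surface dynamics. Let $\phi$ be an area-preserving diffeomorphism of a closed surface $\Sigma$ of genus $g$, with mapping torus $M_\phi$. Let $\Gamma\in H_1(M_\phi)$ be a class of degree $d>\max\{2g-2,0\}$, with associated spin-c structure $\frs_\Gamma$. Assume that $\Gamma$ is \emph{monotone}, that is, $c_1(\frs_\Gamma)$ is a real multiple of the class induced by the area form. Lee--Taubes \cite[Theorem 1.2, Corollary 1.5]{LT} identify the periodic Floer homology (PFH) of $(\phi,\Gamma)$ as a $U$--module:
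\begin{equation}\label{eq_LT}
\HPbar_*(\phi,\Gamma;R)\cong\HMbar^{-*}(M_\phi,\frs_\Gamma,c_b;R).
\end{equation}
Edtmair--Hutchings \cite{EH} derive a Weyl law and quantitative closing lemmas from the existence of $U$--cyclic classes in PFH.

Cristofaro-Gardiner, Pomerleano, Prasad and Zhang \cite{CPPZ} proved that a non-zero $U$--cyclic class exists for every non-torsion $\frs$ and every $R$, and that
\begin{equation}\label{eq_old}
(U^N-1)^{b+1}\,\HMbar_*(Y,\frs,c_b;R)=0 .
\end{equation}
They also found integral classes that are not $U$--cyclic when $b=3$ and $\mu\ne0$, and they raised the problem of describing the whole $U$--module. Lin--Miller Eismeier \cite{LM} computed the $U$--module for torsion $\frs$, in terms of their extended cup homology. For non-torsion $\frs$ they computed the groups using an auxiliary variable $T$, and left open how $T$ is related to $U$.

Our first result determines the $U$--module. To state it, let $\Lambda$ be the exterior algebra over $\Z$ on generators $e_1,\dots,e_n$, and let $\iota_j$ be the odd derivation with $\iota_je_k=\delta_{jk}$. For a two-form $\omega$, the divided powers $\omega^{[k]}=\omega^k/k!$ are integral. Hence $\exp\omega=\sum_k\omega^{[k]}$ makes sense over any ring. For a three-form $\nu$, put
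\begin{equation}\label{eq_hat}
\widehat\nu=\nu+\sum_j\sum_{k\ge2}e_j\,(\iota_j\nu)^{[k]} .
\end{equation}
For any odd form $D$, let $H(D;R)$ be the homology of multiplication by $D$ on $R\otimes\Lambda$. It is $\Z/2$--graded, and even forms act on it by multiplication.

For non-torsion $\frs$, choose a basis $a_1,\dots,a_b$ of $H^1(Y;\Z)$ whose dual basis satisfies $\xi=Ne_1$. Write
\[
\mu=e_1\omega+\nu,\qquad \omega,\nu\in\Lambda'=\Lambda(e_2,\dots,e_b).
\]
The groups $H(\nu;R)$ and $H(\widehat\nu;R)$ will always be formed in $\Lambda'$.

\begin{thm}\label{thm_structure}
For every $Y$, every non-torsion $\frs$ and every $R$, there is an isomorphism of relatively graded $R[U^{\pm1}]$--modules
\begin{equation}\label{eq_main}
\HMbar_*(Y,\frs,c_b;R)\;\cong\; H(\widehat\nu;R)[U^{\pm1}]\big/\big(U^N-\exp\omega\big),
\end{equation}
where the even and odd parts of $H(\widehat\nu;R)$ are placed in degrees $0$ and $-1$. If $R$ contains $\Q$, then $\widehat\nu$ may be replaced by $\nu$. For a torsion spin-c structure $\frs_0$ and any basis of $H^1(Y;\Z)$,
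\begin{equation}\label{eq_torsion}
\HMbar_*(Y,\frs_0;R)\cong H(\widehat\mu;R)[U^{\pm1}].
\end{equation}
\end{thm}

The new statement is \eqref{eq_main}; formula \eqref{eq_torsion} is a closed expression for the module computed in \cite[Theorem 1]{LM}. The Floer cohomology of $Y$ is the Floer homology of $-Y$, and the pair $(-\xi,-\mu)$ is isomorphic to $(\xi,\mu)$. So our results hold for cohomology as well.

We can now say how many $U$--cyclic classes there are, and what their periods are. Following Mark \cite{Mark}, set $h(Y)=\frac12\dim H(\mu;\Q)$.

\begin{thm}\label{thm_cyclic}
Let $\frs$ be non-torsion, and write $M_R=\HMbar_*(Y,\frs,c_b;R)$.
\begin{enumerate}
\item For every $R$, the $R$--module $M_R$ has a free direct summand of rank
\[
N\,h(Y)\ \ge\ N\cdot3^{(b-1)/2}
\]
that consists of $U$--cyclic classes.
\item A class $\sigma\in M_\Z$ is $U$--cyclic if and only if $(U^N-1)\sigma$ is torsion. These classes form a subgroup of rank exactly $Nh(Y)$. This subgroup is all of $M_\Z$ if and only if $\omega$ acts as zero on $H(\nu;\Q)$.
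\item If $R$ has characteristic $m>0$, then $U^{mN}$ is the identity of $M_R$.
\item We have $(U^N-1)^kM_R=0$ whenever $2k\ge b$, and whenever $k!=0$ in $R$.
\item Parts (3) and (4) are optimal over every ring. For all $b,N\ge1$ there is a pair $(Y,\frs)$ with these invariants such that $(U^N-1)^kM_R\neq0$ for every $k$ not covered by (4). If $b\ge3$ and $R$ has characteristic $m>0$, then for this pair $U$ has order exactly $mN$.
\end{enumerate}
\end{thm}

Thus the exponent $b+1$ in \eqref{eq_old} becomes $\lceil b/2\rceil$ in general, and at most $p$ over a field of characteristic $p$. Edtmair observed that \eqref{eq_old} makes every class $U$--cyclic over $\Z/2$ (see \cite{CPPZ}). The period obtained in that way grows with $b$, whereas the period in (3) does not. For PFH we obtain the following.

\begin{cor}\label{cor_PFH}
Let $\Gamma$ be monotone, of degree $d>\max\{2g-2,0\}$. Then
\[
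U^{2(d-g+1)}=1\quad\text{on }\HPbar_*(\phi,\Gamma;\Z/2),
\]
and $(U^{d-g+1}-1)^{g+1}=0$ on $\HPbar_*(\phi,\Gamma;R)$ for every $R$. If $\phi$ is Hamiltonian isotopic to the identity, then
\[
\HPbar_*(\phi,\Gamma;R)\cong\Lambda^*(R^{2g})[U^{\pm1}]\big/\big(U^{d-g+1}-\exp\omega\big),
\]
where $\omega$ is the standard symplectic form. In particular, for $g\ge1$ neither the factor $2$ nor the exponent $g+1$ can be lowered.
\end{cor}

\begin{rmk}
Several ingredients have precedents. The operator $\exp\omega$ appears in Jabuka--Mark's work on $\Sigma\times S^1$ \cite{JM}; see also \cite{FM}. The idea that an integral twisting on a torus is determined by rational invariants is due to Lin--Miller Eismeier \cite{LM}, who implement it with Hirsch algebras. Our use of the universal cover parallels Ozsv\'ath--Szab\'o's use of totally twisted coefficients \cite{OSprop}. The difference from \cite{CPPZ,LM} is that we never compare $U$ with $T$ beyond leading order. We treat $U$ itself as the variable, and identify the differential by a symmetry argument on a larger torus.
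\end{rmk}

One would like to replace $\widehat\nu$ by $\nu$, and $\widehat\mu$ by $\mu$, over every ring. The module $H(\mu;R)[U^{\pm1}]$ is Mark's \emph{cup homology} \cite{Mark}. It is the $E^4$ page of the spectral sequence of \cite[Section 35]{KM}, which comes from the filtration by Morse index and converges to $\HMbar_*(Y,\frs_0;R)$. Ozsv\'ath--Szab\'o \cite[Conjecture 4.10]{OS} conjectured that the analogous spectral sequence for $\HFinfty$ has this $E^4$ page and collapses there; the conjecture is formulated for general $R$ in \cite[Conjecture 1]{FM}. An isomorphism with cup homology over $\Z$ is asked about in the introduction of \cite{LM}, and is conjectured in \cite[Conjecture 2]{FM} on the basis of extensive computer calculations. Our last theorem shows that the correction terms are needed.

\begin{thm}\label{thm_counter}
For every prime $p$ there is a three-manifold $Y$ with $b_1(Y)=8p-2$ and
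\[
\dim H(\widehat\mu;\F_p)<\dim H(\mu;\F_p).
\]
For every torsion $\frs_0$ on $Y$ and for $R=\Z$ or $\F_p$, the module $\HMbar_*(Y,\frs_0;R)$ is not isomorphic to cup homology, and the Morse index spectral sequence does not collapse at $E^4$.
\end{thm}

By the isomorphism $\HMbar\cong\HFinfty$ of Kutluhan--Lee--Taubes \cite{KLT} and universal coefficients, this has the following consequence.

\begin{cor}\label{cor_HF}
For $R=\Z$, and for $R=\F_p$ with $p$ any prime, $\HFinfty(Y,\frs_0;R)$ is not always isomorphic to cup homology. In particular, the Ozsv\'ath--Szab\'o conjecture fails with $\F_p$ coefficients.
\end{cor}

\begin{rmk}
For $p=2$, Corollary \ref{cor_HF} contradicts \cite[Theorem 1.1]{Lid}, which asserts an isomorphism with cup homology over $\F_2$. We have not traced the discrepancy to a particular step of that argument. However, our example for $p=2$ can be checked without Theorem \ref{thm_structure}. It uses only the parts of $\widehat\mu$ of degree $3$ and $5$, and modulo $2$ the latter is the insertion square $\mu^{\circ2}$ of \cite{LM}. So the same conclusion follows from \cite[Theorem 1]{LM} and the calculation in Section \ref{sec_counter}. This example has $b=14$, while the search reported in \cite{LM} had $b\le12$. Over $\Z$ we do not compare the monopole and Heegaard spectral sequences, so integral non-collapse is claimed only for the former.
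\end{rmk}

\section{Proofs}

We begin with some algebra, and then prove the three theorems in order.

\subsection{Perturbed Koszul complexes}

Let $G$ be a free abelian group with basis $a_1,\dots,a_n$ and dual basis $e_1,\dots,e_n$. Put $\Lambda=\Lambda(e_1,\dots,e_n)$ and $E=\Lambda^*G$. Let $e_j$ act on $E$ as the odd derivation with $e_j(a_k)=\delta_{jk}$. This makes $E$ a free $\Lambda$--module on $a_1\wedge\dots\wedge a_n$.

For a commutative ring $A$ and an odd element $D\in A\otimes\Lambda$, let $K(D)$ be the $\Z/2$--graded complex $(A\otimes E,D)$. Up to a shift, it is $A\otimes\Lambda$ with differential given by multiplication by $D$. Hence a parity-preserving $A$--algebra automorphism $\Phi$ of $A\otimes\Lambda$ gives an even isomorphism $K(D)\cong K(\Phi(D))$.

We use two rings,
\[
S=\Z[G]=\Z[t_1^{\pm1},\dots,t_n^{\pm1}]\ \subset\ \hS=\Q[[z_1,\dots,z_n]],\qquad t_j=\exp z_j,
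\]
where $\hS$ is the completed symmetric algebra of $G\otimes\Q$. Set
\[
\kappa_t=\sum_j(t_j-1)e_j,\qquad \kappa_z=\sum_jz_je_j .
\]
The inclusion $S\subset\hS$ and the element $\kappa_z$ do not depend on the basis.

Let $(A,\kappa,A_0)$ be one of $(S,\kappa_t,\Z)$, $(\hS,\kappa_t,\Q)$, $(\hS,\kappa_z,\Q)$. In each case $K=K(\kappa)$ is a Koszul resolution of the $A$--module $A_0$. Say that an $A$--linear endomorphism of $A\otimes E$ has \emph{weight} $i$ if it lowers the exterior degree by $i$. The map $\Hom_A(K,K)\to\Hom_A(K,A_0)$ is a quasi-isomorphism. Its target has zero differential, and $A_0\otimes\Lambda$ maps isomorphically onto this target. Writing $[\ ,\ ]$ for the graded commutator, we conclude:
\begin{itemize}
\item[($*$)] If $\psi$ has weight $i$ and $[\kappa,\psi]=0$, then $\psi=\lambda+[\kappa,\theta]$ for some $\theta$ of weight $i-1$ and a unique $\lambda\in A_0\otimes\Lambda^i$. Here $\Lambda^i=0$ for $i<0$.
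\end{itemize}

A \emph{perturbation of $\kappa$} is a $\Z/2$--graded complex $(A\otimes E,d)$ with $d=\kappa+d_3+d_5+\cdots$, where $d_i$ has weight $i$. Filtering by exterior degree shows that its homology is $A_0$, generated by $1\in E$. This filtration is finite, and its quotients are free modules with zero differential. Therefore:
\begin{itemize}
\item[($**$)] If $P$ is a perturbation of $\kappa$, then $\Hom_A(P,-)$ preserves quasi-isomorphisms. In particular, chain maps out of $P$ lift through quasi-isomorphisms, up to homotopy.
\end{itemize}

Call $\eta\in A_0\otimes\Lambda$ \emph{admissible} if $\eta=\eta_3+\eta_5+\cdots$ with $\eta_i$ of degree $i$.

\begin{lem}\label{lem_normal}
\leavevmode
\begin{enumerate}
\item Every perturbation of $\kappa$ is isomorphic to $K(\kappa+\eta)$ for some admissible $\eta$. The isomorphism is the identity plus terms of positive even weight.
\item Let $\eta,\eta'$ be admissible. If an even $A$--linear chain map $K(\kappa+\eta)\to K(\kappa+\eta')$ is non-zero on homology, then $\eta=\eta'$.
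\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $d_j\in A_0\otimes\Lambda^j$ for $3\le j<i$. An odd element of an exterior algebra has square zero, so the weight $i+1$ part of $d^2=0$ reads $[\kappa,d_i]=0$. By ($*$), we have $d_i=\eta_i+[\kappa,\theta]$. Replacing $d$ by $(1+\theta)d(1+\theta)^{-1}$ changes $d_i$ to $\eta_i$ and does not affect lower weights. The process stops after finitely many steps.

(2) Call the differentials $d,d'$ and the map $\psi=\sum\psi_i$, where $\psi_i$ has even, possibly negative, weight $i$. Suppose that $\eta\ne\eta'$, and let $m\ge3$ be the lowest degree in which they differ. Assume that $\psi_j\in A_0\otimes\Lambda^j$ for all $j<i$; this holds when $i$ is very negative. Even forms are central, so the weight $i+1$ part of $d'\psi=\psi d$ is
\begin{equation}\label{eq_obstruction}
[\kappa,\psi_i]+\sum_{0\le j<i}(\eta'-\eta)_{i+1-j}\,\psi_j=0 .
\end{equation}
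If $i<m-1$, the sum vanishes, and ($*$) gives $\psi_i=\lambda+[\kappa,\theta]$. Replace $\psi$ by the homotopic map $\psi-d'\theta-\theta d$. Then $\psi_i=\lambda$, and the induction continues.

When we reach $i=m-1$, the map $\psi$ acts on homology as the scalar $\psi_0\in A_0$, so $\psi_0\neq0$. Equation \eqref{eq_obstruction} now says $[\kappa,\psi_{m-1}]+\psi_0(\eta'_m-\eta_m)=0$. This contradicts the uniqueness in ($*$).
\end{proof}

Let $P$ be a perturbation of $\kappa_t$ over $S$. Each $(t_j-1)/z_j$ is a unit of $\hS$ with constant term $1$. Rescaling the generators $a_j$ of $E$ by these units turns $\hS\otimes_SP$ into a perturbation of $\kappa_z$. By Lemma \ref{lem_normal}, there is a unique admissible $\zeta(P)\in\Q\otimes\Lambda$ for which there is an even isomorphism
\[
\hS\otimes_SP\cong K(\kappa_z+\zeta(P)).
\]

\begin{lem}\label{lem_zeta}
\leavevmode
\begin{enumerate}
\item If $P,P'$ are perturbations of $\kappa_t$ over $S$ and $\zeta(P)=\zeta(P')$, then $P\cong P'$ over $S$. The isomorphism is the identity plus terms of positive even weight.
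\item Let $\rho:G\to G'$ be a homomorphism of lattices, each with an arbitrary basis. Let $P,P'$ be perturbations over $\Z[G],\Z[G']$. If there is an even, $\rho$--semilinear chain map $P\to P'$ that is non-zero on homology, then $\zeta(P)=\rho^*\zeta(P')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem_normal}(1), $P\cong K(\kappa_t+\eta)$ and $P'\cong K(\kappa_t+\eta')$ with $\eta,\eta'$ integral. These complexes become isomorphic over $\hS$. Lemma \ref{lem_normal}(2), applied to $(\hS,\kappa_t,\Q)$, gives $\eta=\eta'$.

(2) Write $\zeta=\zeta(P)$ and $\zeta'=\zeta(P')$, and let $K'$ be the complex $K(\kappa_z+\zeta')$ for $G'$. Regard $K'$ as a complex of $\hS$--modules through $\rho$. Extending scalars gives an $\hS$--linear chain map $K(\kappa_z+\zeta)\to K'$ that is non-zero on homology. Applying $\rho$ to both factors of $\hS\otimes E$ gives a chain map $K(\kappa_z+\rho^*\zeta')\to K'$. It sends $1$ to $1$, so it is a quasi-isomorphism. Lift the first map through the second by ($**$), and apply Lemma \ref{lem_normal}(2).
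\end{proof}

Next we construct integral complexes whose invariant is a given three-form $\mu\in\Lambda^3$. Define
\[
D_\mu=\sum_je_j\big(t_j\exp(\iota_j\mu)-1\big)-2\mu\ \in\ S\otimes\Lambda .
\]
Since $\sum_je_j\iota_j\mu=3\mu$, setting all $t_j=1$ turns $D_\mu$ into $\widehat\mu$. If $\mu=e_1\omega+\nu$ with $\omega,\nu\in\Lambda'=\Lambda(e_2,\dots,e_n)$, define also
\[
D'_\mu=e_1(t_1\exp\omega-1)+D_\nu ,
\]
where $D_\nu$ is formed using the indices $2,\dots,n$. Both $K(D_\mu)$ and $K(D'_\mu)$ are perturbations of $\kappa_t$ over $S$.

\begin{prop}\label{prop_models}
We have $\zeta(K(D_\mu))=\zeta(K(D'_\mu))=\mu$. Moreover, if $R\supset\Q$, there is an isomorphism $H(\mu;R)\cong H(\widehat\mu;R)$ that commutes with the action of even forms.
\end{prop}

\begin{proof}
For the first assertion it suffices to find parity-preserving automorphisms of $\hS\otimes\Lambda$ that carry $\kappa_z+\mu$ to $D_\mu$ and to $D'_\mu$.

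\emph{Step 1. The element $D_\mu$.} The argument is a version, in odd variables, of the proof of Tougeron's determinacy theorem \cite{Tou}. Let $w_j=z_j+\iota_j\mu$. Let $J$ be the ideal generated by these central elements, and let $I$ be the nilpotent ideal generated by the $e_j$. With $F(w)=(\exp w-1-w)/w^2$, we have
\begin{equation}\label{eq_square}
D_\mu=\sum_je_j(\exp w_j-1)-2\mu=\kappa_z+\mu+\sum_je_jF(w_j)\,w_j^2 .
\end{equation}
We look for an algebra map with $\Phi(e_j)=e_j+\varepsilon_j$, where $\varepsilon_j=\sum_lX_{jl}w_l$ and the $X_{jl}$ are odd. Expanding the cubic form $\mu$ gives
\begin{equation}\label{eq_taylor}
\Phi(\kappa_z+\mu)=\kappa_z+\mu+\sum_j\varepsilon_jw_j+\sum_{j,k}\varepsilon_j\varepsilon_k\beta_{jk},
\end{equation}
where each $\beta_{jk}$ is a fixed integral linear combination of the $e_l$ and the $\varepsilon_l$. Comparing with \eqref{eq_square}, it is enough to solve
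\[
X_{lm}=\delta_{lm}\,e_lF(w_l)-\sum_{j,k}X_{jl}X_{km}\beta_{jk}.
\]
Odd elements lie in $I$. So if two odd matrices $X$ agree modulo $I^r$, the corresponding right-hand sides are odd and agree modulo $I^{r+2}$. Iteration from $X=0$ therefore reaches a solution in finitely many steps. For this solution, $\Phi(e_j)\equiv e_j(t_j-1)/z_j$ modulo $I^3$, so $\Phi$ is an automorphism. By construction $\Phi(\lambda)-\lambda\in J$ for every $\lambda$. Applying this to $\Phi^{-1}(\lambda)$ gives
\begin{equation}\label{eq_modJ}
\Phi^{-1}(\lambda)-\lambda\in J .
\end{equation}

\emph{Step 2. The element $D'_\mu$.} Let $\Phi$ and $w_2,\dots,w_n$ be given by Step 1 for $\nu$. Extend $\Phi$ linearly over $\hS$, with $\Phi(e_1)=e_1$. Put $y=z_1+\omega$ and $B=\sum_{j\ge2}z_je_j+\nu$, so that $\kappa_z+\mu=e_1y+B$. The automorphism that multiplies $e_1$ by $(\exp y-1)/y$ carries this element to
\[
e_1(t_1\exp\omega-1)+B .
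\]
By \eqref{eq_modJ}, we can write $t_1\Phi^{-1}(\exp\omega)=t_1\exp\omega+\sum_{j\ge2}\gamma_jw_j$ with $\gamma_j\in\hS\otimes\Lambda'$ even. The automorphism $e_j\mapsto e_j+e_1\gamma_j$ ($j\geq2$) fixes all multiples of $e_1$. As in \eqref{eq_taylor}, it sends $B$ to $B+e_1\sum\gamma_jw_j$. We arrive at
\[
e_1\big(t_1\Phi^{-1}(\exp\omega)-1\big)+B,
\]
and $\Phi$ carries this to $D'_\mu$.

\emph{Step 3. The last assertion.} Setting all $z_j=0$ in Step 1 gives an automorphism $\Phi_0$ of $\Q\otimes\Lambda$ with $\Phi_0(\mu)=\widehat\mu$. It induces an isomorphism $H(\mu;R)\cong H(\widehat\mu;R)$, under which the action of $\Phi_0^{-1}(\lambda)$ corresponds to that of $\lambda$. By \eqref{eq_modJ}, these two forms differ by an element of the ideal generated by the $\iota_j\mu$. This ideal acts as zero on $H(\mu;R)$, because multiplication by $\iota_j\mu$ is the operator $[\iota_j,\mu]$.
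\end{proof}

\subsection{The $U$--module structure}

This section proves Theorem \ref{thm_structure}. We first collect what we need from Kronheimer--Mrowka's theory of coupled Morse homology.

Let $\T=(G\otimes\mathbb{R})/G$, and let $L$ be a family of self-adjoint operators over $\T$ in the sense of \cite[Section 33.1]{KM}. Homotopy classes of such families correspond bijectively to elements of $[\T,\mathrm{U}(\infty)]=K^1(\T)$. Since $\T$ is a torus, the Chern character identifies this group with $H^{\mathrm{odd}}(\T;\Z)=\Lambda^{\mathrm{odd}}$.

Choose a Morse function $f$ and regular auxiliary data. The coupled Morse complex $\bar C(\T,L)$ is the free abelian group on pairs consisting of a critical point and an eigenline of $L$ at that point. Its differential $\partial$ and its chain map $U$ count solutions lying over negative gradient trajectories of $f$. Lifting these trajectories to the universal cover $G\otimes\mathbb{R}$ gives a complex $\tC$. It has a chain map $U$ and a commuting free action of $G$, and its coinvariants are $\bar C(\T,L)$. In other words, $\tC$ is the coupled Morse complex with local coefficients in $\Z[\pi_1\T]$.

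On the universal cover, the eigenvalues of $L$ can be labelled continuously by the integers, in increasing order. So $\tC$ has generators $(q,i)$, where $q$ is a critical point in the cover and $i\in\Z$. It is $\Z$--graded by $\ind q+2i$, and $\partial$ and $U$ have degrees $-1$ and $-2$. The deck transformation $[a]$ given by $a\in G$ acts by
\[
[a](q,i)=(q+a,\,i+s(a)).
\]
Here $s:G\to\Z$ is given by spectral flow. Up to a universal sign, it is the degree one part of $\ch L$.

\begin{prop}[Kronheimer--Mrowka]\label{prop_KM}
\leavevmode
\begin{enumerate}
\item Let $\partial_f$ be the Morse differential of the cover. Then $\partial(q,i)-(\partial_fq,i)$ involves only critical points of index at most $\ind q-3$, and $U(q,i)-(q,i-1)$ involves only critical points of index at most $\ind q-2$.
\item The complexes $\tC$ of two homotopic families, with any regular choices, are related by a $G$--equivariant chain homotopy equivalence. It has degree zero for suitable labellings, and it commutes with $U$ up to a $G$--equivariant chain homotopy.
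\item Let $G=H^1(Y;\Z)$, and let $L$ be the family of Dirac operators of $\frs$. Then $\bar C(\T,L)\otimes R$ computes the $U$--module $\HMbar_*(Y,\frs,c_b;R)$, or $\HMbar_*(Y,\frs;R)$ if $\frs$ is torsion. Moreover $\ch L=\pm\xi\pm\mu$, with universal signs.
\item For the torsion spin-c structure on the three-torus, $\HMbar_*$ is $\Z^3$ in every degree.
\end{enumerate}
\end{prop}

For (1), see \cite[Sections 33.3 and 34]{KM}; the statement about $U$ is spelled out in \cite[Section 2.1]{CPPZ}. Part (2) is the invariance of coupled Morse homology \cite[Section 33.3]{KM}, with local coefficients. The continuation maps and homotopies count solutions lying over paths in $\T$, so they lift to the cover in the same way as $\partial$ and $U$. Parts (3) and (4) are in \cite[Section 35]{KM}; see in particular Lemma 35.1.2 and Theorem 35.1.6 there, and also \cite[Section 6]{LM} and \cite[Section 2.1]{CPPZ} for the $U$--map.

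Given a basis of $G$, with coordinates $x_j$ on $\T$, we use the flat metric and $f=-\sum_j\cos2\pi x_j$. The critical points in the cover are the translates of the points $q_I=\frac12\sum_{j\in I}a_j$, for $I\subset\{1,\dots,n\}$. Their unstable manifolds are the open cells of the unit cubical grid, so the Morse complex of the cover is $K(\kappa_t)$.

By Proposition \ref{prop_KM}(1), $U$ is bijective on $\tC$. We make $\tC$ a complex of $S[U^{\pm1}]$--modules by letting $a\in G$ act as the degree zero operator
\begin{equation}\label{eq_t}
t^a=[a]\,U^{s(a)} .
\end{equation}
Then $t^aU^i(q_I,0)$ equals $(q_I+a,-i)$ plus terms of lower Morse index. Hence the elements $(q_I,0)$ form a basis of $\tC$ over $S[U^{\pm1}]$. By homogeneity and Proposition \ref{prop_KM}(1),
\begin{equation}\label{eq_Ctilde}
\tC=S[U^{\pm1}]\otimes E,\qquad \partial=\kappa_t+U^{-1}d_3+U^{-2}d_5+\cdots,
\end{equation}
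where $d_i$ is an endomorphism of $S\otimes E$ of weight $i$. Thus
\[
P(L)=\tC/(U-1)\tC
\]
is a perturbation of $\kappa_t$ over $S$, and it determines $\tC$.

\begin{lem}\label{lem_natural}
The form $\zeta(P(L))$ depends only on $x=\ch L\in\Lambda^{\mathrm{odd}}$; denote it by $\zeta(x)$. If $\rho:G\to G'$ is an isomorphism onto a direct summand, then $\zeta(\rho^*x')=\rho^*\zeta(x')$ for every odd integral form $x'$ on $G'$.
\end{lem}

\begin{proof}
Let $\tC_1,\tC_2$ come from homotopic families, possibly using different bases of $G$. We first make the equivalence of Proposition \ref{prop_KM}(2) commute strictly with $U$. Let $u$ be a new variable of degree $-2$. There are exact sequences
\[
0\to\tC_j[u^{\pm1}]\xrightarrow{\ u-U\ }\tC_j[u^{\pm1}]\to\tC_j\to0
\]
of complexes with commuting actions of $G$ and $u^{\pm1}$, where $u$ acts on the last term as $U$. So the mapping cone of $u-U$ maps quasi-isomorphically to $\tC_j$. The equivalence and the homotopy of Proposition \ref{prop_KM}(2) define a quasi-isomorphism between the two cones, and it commutes with $G$ and $u$.

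Hence $\tC_1$ and $\tC_2$ are joined by a zigzag of degree zero, $S[U^{\pm1}]$--linear quasi-isomorphisms. Setting $U=1$ is exact on graded modules. So by ($**$) we obtain an even $S$--linear quasi-isomorphism between the two complexes $P(L)$. Lemma \ref{lem_zeta}(2), with $\rho$ the identity, proves the first claim.

For the second claim, extend $\rho(a_1),\dots,\rho(a_n)$ to a basis of $G'$. Then $\T$ is the subtorus of $\T'$ on which the remaining coordinates sit at the minimum of $-\cos2\pi x$. Every trajectory that starts at a critical point in $\T$ stays in $\T$, and the normal part of the linearized gradient equation along it is invertible. So regular data for a family $L'$ on $\T'$ restrict to regular data for $L'|_\T$, and the moduli spaces that start at generators over $\T$ are the same for both. The inclusion of generators therefore commutes with $\partial$, $U$ and $G$. It gives a $\rho$--semilinear chain map $P(L'|_\T)\to P(L')$ that sends $1$ to $1$. Now apply Lemma \ref{lem_zeta}(2).
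\end{proof}

Naturality is enough to compute $\zeta$ for the classes that concern us.

\begin{prop}\label{prop_symmetry}
There is a universal sign $c=\pm1$ such that $\zeta(\xi+\mu)=c\mu$ for every $G$, every $\xi\in\Lambda^1$ and every $\mu\in\Lambda^3$.
\end{prop}

\begin{proof}
\emph{Step 1. The three-torus.} Let $v$ be the standard volume form on $\Z^3$, and let $\ch L=v$. By Lemma \ref{lem_normal}(1), $P(L)\cong K(\kappa_t+cv)$ for an integer $c$. The rescaling that turns $\kappa_t$ into $\kappa_z$ multiplies $v$ by a power series with constant term $1$. This does not change the form $\lambda$ in ($*$), so $\zeta(v)=cv$.

Here $s=0$, so $\bar C(\T,L)$ is obtained by setting $t_j=1$. The sum of its homology groups in two consecutive degrees is thus $\Z^8$ if $c=0$, and $\Z^6\oplus\Z/c$ otherwise. In a suitable basis, $L$ is homotopic to the Dirac family of the three-torus. Parts (3) and (4) of Proposition \ref{prop_KM} now give $c=\pm1$.

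\emph{Step 2. A universal example.} Write $\mu=\sum_{i=1}^r\alpha_i\beta_i\gamma_i$ with $\alpha_i,\beta_i,\gamma_i\in\Lambda^1$. Let
\[
G'=G\oplus\Z\oplus(\Z^3)^r,\qquad x'=e_0+v_1+\dots+v_r,
\]
where $e_0$ is the coordinate on $\Z$ and $v_i$ is the volume form of the $i$th copy of $\Z^3$. The map
\[
\rho=(\mathrm{id},\xi,\alpha_1,\beta_1,\gamma_1,\dots,\alpha_r,\beta_r,\gamma_r):G\to G'
\]
is an isomorphism onto a direct summand, and $\rho^*x'=\xi+\mu$. So it suffices to show that $\zeta(x')=c\sum v_i$.

By Lemma \ref{lem_natural}, every automorphism of $G'$ that fixes $x'$ also fixes $\zeta(x')$. Expand $\zeta(x')$ in monomials, and use three kinds of automorphisms.
\begin{itemize}
\item Changing the sign of one basis vector of $G$ shows that no monomial involves the coordinates of $G$.
\item Changing two signs in one copy of $\Z^3$ shows that each monomial contains all three of its coordinates or none of them.
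\item Exchanging the $i$th and $j$th copies of $\Z^3$ negates any monomial containing $v_iv_j$, because $v_i$ and $v_j$ are odd. So no such monomial occurs.
\end{itemize}
The remaining monomials are $1$, $e_0$, $v_i$ and $e_0v_i$. Since $\zeta(x')$ is admissible, it equals $\sum c_iv_i$. Restricting to the $i$th copy of $\Z^3$ and using Step 1 gives $c_i=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_structure}]
\emph{Step 1. The computation up to signs.} Let $L$ be the Dirac family. By Propositions \ref{prop_KM}(3) and \ref{prop_symmetry}, we have $\zeta(P(L))=\epsilon\mu$ for a universal sign $\epsilon$. By Lemma \ref{lem_zeta}(1) and Proposition \ref{prop_models}, $P(L)\cong K(D)$ over $S$, where $D$ is either $D_{\epsilon\mu}$ or $D'_{\epsilon\mu}$.

Multiply the weight $2k$ part of this isomorphism by $U^{-k}$. In view of \eqref{eq_Ctilde}, this gives an $S[U^{\pm1}]$--linear isomorphism
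\begin{equation}\label{eq_chain}
\tC\cong\Big(S[U^{\pm1}]\otimes\Lambda,\ \sum_kU^{-k}D^{(2k+1)}\Big),
\end{equation}
where $D^{(j)}$ is the degree $j$ part of $D$. It preserves relative gradings, with $\Lambda^i$ in degree $-i$, and it takes the Morse index filtration to the filtration by exterior degree. By \eqref{eq_t}, we recover $\bar C(\T,L)$ by setting $t_j=U^{s(a_j)}$. We do so, and tensor with $R$.

The powers $U^{-k}$ can be removed by the automorphism that multiplies forms of degree $i$ by $U^{\lfloor i/2\rfloor}$. If $\lambda$ has degree $2k$, this automorphism conjugates the operator $U^{-k}\lambda$ to $\lambda$. If $\lambda$ has degree $2k+1$, it conjugates $U^{-k}\lambda$ to the operator that is $\lambda$ on even forms and $U\lambda$ on odd forms. The extra factor $U$ does not affect kernels or images.

If $\frs$ is torsion, take $D=D_{\epsilon\mu}$. Then $s=0$, and the homology is $H(\widehat{\epsilon\mu};R)[U^{\pm1}]$.

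If $\frs$ is not torsion, take $D=D'_{\epsilon\mu}$. Then $t_1=U^{\pm N}$ and $t_j=1$ for $j\ge2$. The splitting $\Lambda=\Lambda'\oplus e_1\Lambda'$ exhibits the complex as the mapping cone of $U^{\pm N}\exp(\epsilon U^{-1}\omega)-1$ on $R[U^{\pm1}]\otimes\Lambda'$. After rescaling $\Lambda'$ as above, the induced map on homology is
\[
U^{\pm N}\exp(\epsilon\omega)-1\quad\text{acting on}\quad H(\widehat{\epsilon\nu};R)[U^{\pm1}].
\]
Up to an invertible factor this is $U^N-\exp(\epsilon'\omega)$, for a universal sign $\epsilon'$. It is injective, as one sees from the highest power of $U$. So the Floer homology is its cokernel. Writing $M(\nu,\omega)$ for the right side of \eqref{eq_main}, we have shown that
\[
\HMbar_*(Y,\frs,c_b;R)\cong M(\epsilon\nu,\epsilon'\omega).
\]

\emph{Step 2. The signs do not matter.} Let $\tau$ multiply forms of degree $i$ by $(-1)^{\lfloor i/2\rfloor}$. The degree $2k+1$ part of $\widehat\nu$ is homogeneous of degree $k$ in $\nu$. So on forms of degree $i$ we have
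\[
\tau\circ\widehat\nu=(-1)^i\,\widehat{(-\nu)}\circ\tau,\qquad \tau\circ\exp\omega=\exp(-\omega)\circ\tau .
\]
Hence $M(\nu,\omega)\cong M(-\nu,-\omega)$. In the same way $H(\widehat\mu;R)\cong H(\widehat{-\mu};R)$, which proves \eqref{eq_torsion}.

Now apply Step 1 to the basis $a_1,\epsilon\epsilon'a_2,\dots,\epsilon\epsilon'a_b$. This multiplies the coefficients of $\nu$ by $\epsilon\epsilon'$ and leaves those of $\omega$ unchanged. The result is $M(\epsilon'\nu,\epsilon'\omega)\cong M(\nu,\omega)$, which proves \eqref{eq_main}. The statement for $R\supset\Q$ follows from the last assertion of Proposition \ref{prop_models}, applied to $\nu$.
\end{proof}

\subsection{The $U$--cyclic elements}

\begin{proof}[Proof of Theorem \ref{thm_cyclic}]
Let $V=H(\widehat\nu;R)$. By Theorem \ref{thm_structure},
\begin{equation}\label{eq_sum}
M_R=V\oplus UV\oplus\dots\oplus U^{N-1}V,
\end{equation}
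and $U^N$ acts on each summand as $\exp\omega$. We treat the parts in the order (3), (4), (5), (2), (1).

For (3), note that $U^{mN}$ acts as $\exp(m\omega)=1+\sum_{l\ge1}m^l\omega^{[l]}$, which is $1$ in characteristic $m$.

For (4), we use the identity
\[
(\exp\omega-1)^k=k!\sum_{l\ge k}s_{l,k}\,\omega^{[l]}
\]
in $\Lambda'$, where the integers $s_{l,k}$ are the Stirling numbers of the second kind. The right side vanishes over $R$ if $k!=0$ in $R$. It also vanishes if $2k\geq b$, since $\Lambda'$ has $b-1$ generators.

For (5), let $\Sigma$ have genus $g=\lfloor(b-1)/2\rfloor$. Take $Y=\Sigma\times S^1$ if $b$ is odd, and $Y=(\Sigma\times S^1)\#(S^2\times S^1)$ if $b$ is even. Let $c_1(\frs)$ be Poincar\'e dual to $2N$ times the circle factor of $\Sigma\times S^1$. In a suitable basis, $\nu=0$ and $\omega=e_2e_3+\dots+e_{2g}e_{2g+1}$, so $V=R\otimes\Lambda'$. If $2k<b$, then $k\le g$, and the coefficient of $e_2e_3\cdots e_{2k+1}$ in $(\exp\omega-1)^k$ is $k!$. This proves the first claim. The order of $U$ is a multiple of $N$, because $U$ permutes the summands of \eqref{eq_sum} cyclically. If $b\geq3$, then $\exp(l\omega)=1$ only when $l=0$ in $R$. So the order is $mN$.

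For (2), note that $M_\Z$ is finitely generated, and that $U^N$ is unipotent on $M_\Q=M_\Z\otimes\Q$ by (4). In characteristic zero, a vector that is periodic under a unipotent map is fixed by it. So if $\sigma$ is $U$--cyclic, then $(U^N-1)\sigma$ is torsion. Conversely, if $(U^N-1)\sigma$ is torsion, then $U^N$ permutes the finite set $\sigma+\mathrm{Tors}(M_\Z)$, and $\sigma$ is $U$--cyclic.

Over $\Q$, the operator $\exp\omega-1$ is $\omega$ times an invertible operator commuting with $\omega$. So by Theorem \ref{thm_structure}, the subgroup $M^{\mathrm{cyc}}$ of $U$--cyclic classes has rank
\[
N\dim\ker\big(\omega:H(\nu;\Q)\to H(\nu;\Q)\big),
\]
and it equals $M_\Z$ exactly when this map is zero. The complex $(\Q\otimes\Lambda,\mu)$ is the mapping cone of $\omega$ on $(\Q\otimes\Lambda',\nu)$. Hence $\dim H(\mu;\Q)=2\dim\ker\omega$, and the rank is $Nh(Y)$.

For (1), part (2) shows that $M_\Z/M^{\mathrm{cyc}}$ is torsion-free. So $M^{\mathrm{cyc}}$ contains a free direct summand of $M_\Z$ of rank $Nh(Y)$. By universal coefficients, the $U$--equivariant map $M_\Z\otimes R\to M_R$ is a split injection of $R$--modules. This gives the required summand of $M_R$.

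The lower bound for $h(Y)$ is due to Mark \cite{Mark}; here is the argument. The complex $(\Q\otimes\Lambda,\mu)$ splits into three subcomplexes according to degree modulo $3$. Let $\chi_0,\chi_1,\chi_2$ be their Euler characteristics. For each cube root of unity $\lambda$ we have $\sum\chi_r\lambda^r=(1-\lambda)^b$. Thus $\sum\chi_r=0$ and $\sum\chi_r^2=2\cdot3^{b-1}$. Put $\chi=\max|\chi_r|$. The first identity gives $\sum|\chi_r|=2\chi$ and $\sum\chi_r^2\le2\chi^2$. Therefore $h(Y)\ge\chi\ge3^{(b-1)/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_PFH}]
The class $c_1(\frs_\Gamma)$ evaluates to $2(d-g+1)>0$ on the fiber, so $N$ divides $d-g+1$. Also $b_1(M_\phi)\le2g+1$. The first two claims now follow from \eqref{eq_LT} and parts (3) and (4) of Theorem \ref{thm_cyclic}. If $\phi$ is Hamiltonian isotopic to the identity, then monotonicity identifies $(M_\phi,\frs_\Gamma)$ with the example in the proof of part (5), with $b=2g+1$ and $N=d-g+1$.
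\end{proof}

\subsection{Necessity of the correction terms}\label{sec_counter}

This section proves Theorem \ref{thm_counter}. The example comes from the triple cup product of $\Sigma\times S^1$ by restriction of scalars from a quadratic ring. The reason it works is that $\omega\mapsto\omega^{[p]}$ is not linear over $\F_{p^2}$.

\begin{proof}[Proof of Theorem \ref{thm_counter}]
\emph{Step 1. The manifold.} Choose a monic quadratic polynomial over $\Z$ that is irreducible modulo $p$, and call its roots $\alpha,\bar\alpha$. The ring $\mathcal O=\Z_{(p)}[\alpha]$ is local, with $\mathcal O/p=\F_{p^2}$. The elements $\alpha-\bar\alpha$ and $\alpha-i$, for $i\in\Z$, are units of $\mathcal O$.

Let $g=2p-1$. Let $\Lambda$ be the exterior algebra on the $8p-2$ generators $e_1,e_2$ and $x_i,x_i',y_i,y_i'$, where $1\le i\le g$. In $\mathcal O\otimes\Lambda$ put
\[
u_i=x_i+\alpha x_i',\qquad v_i=y_i+\alpha y_i',\qquad w=\sum_{i=1}^gu_iv_i,
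\]
and define $\bar u_i,\bar v_i,\bar w$ in the same way using $\bar\alpha$. The elements $e_1,e_2,u_i,v_i,\bar u_i,\bar v_i$ form a basis of $\mathcal O\otimes\Lambda^1$. The forms
\[
\omega_1=w+\bar w,\qquad\omega_2=\alpha w+\bar\alpha\bar w,\qquad\mu=e_1\omega_1+e_2\omega_2
\]
have integer coefficients in the original generators. By a theorem of Sullivan \cite{Sul}, every integral three-form on a lattice is the triple cup product of a closed oriented three-manifold. Let $Y$ realize $\mu$. We form $\widehat\mu$ using the original, integral generators.

\emph{Step 2. A boundary for $\widehat\mu$.} We have $\iota_1\mu=\omega_1$ and $\iota_2\mu=\omega_2$. Every other $\iota_j\mu$ lies in the ideal $(e_1,e_2)$, so its higher divided powers are multiples of $e_1e_2$. Hence \eqref{eq_hat} gives
\[
\widehat\mu\equiv e_1(\exp\omega_1-1)+e_2(\exp\omega_2-1)\pmod{e_1e_2}.
\]
Define elements of $\mathcal O\otimes\Lambda$ by
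\[
Z=\bar u_1\cdots\bar u_g,\qquad\delta=\exp w-1,\qquad r=\sum_{k=1}^{p-1}\binom\alpha k\delta^{k-1}.
\]
We compute over the fraction field of $\mathcal O$. Since $\bar wZ=0$, we have $(\exp\omega_1)Z=(1+\delta)Z$ and $(\exp\omega_2)Z=(1+\delta)^\alpha Z$. Therefore
\begin{align*}
\widehat\mu\,(e_1+re_2)Z&=e_1e_2\big(r\delta-(1+\delta)^\alpha+1\big)Z\\
&=-e_1e_2\sum_{k\ge p}\binom\alpha k\delta^kZ .
\end{align*}
The lowest degree term of this boundary is $-\alpha(\alpha-1)\cdots(\alpha-p+1)\,\Omega$, where
\[
\Omega=e_1e_2\,w^{[p]}Z .
\]
So it is a unit multiple of $\Omega$.

\emph{Step 3. The form $\Omega$ is not a multiple of $\mu$, even modulo $p$.} Use the monomials in $e_1,e_2,u_i,v_i,\bar u_i,\bar v_i$ as a basis of $\mathcal O\otimes\Lambda$. For $I\subset\{1,\dots,g\}$, write $w_I=\prod_{i\in I}u_iv_i$. Let $\ell$ be the $\mathcal O$--linear functional that equals $1$ on $e_1e_2w_IZ$ whenever $|I|=p$, and vanishes on all other monomials. Then
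\[
\ell(\Omega)=\binom{2p-1}{p}\equiv1\pmod p .
\]

On the other hand, $\mu=(e_1+\alpha e_2)w+(e_1+\bar\alpha e_2)\bar w$. The functional $\ell$ kills all multiples of $\bar w$, since each of their monomials contains some $\bar v_i$. So for a monomial $\lambda$, we have $\ell(\mu\lambda)=0$ unless $\lambda=\pm e_jw_IZ$ with $j\in\{1,2\}$ and $|I|=p-1$. In that case each of the $g-(p-1)=p$ indices outside $I$ makes the same contribution to $\ell(\mu\lambda)$. Thus $\ell$ vanishes modulo $p$ on all multiples of $\mu$.

\emph{Step 4. Conclusion.} Work over $\F_{p^2}$. A subspace of $\F_{p^2}\otimes\Lambda$ has the same dimension as the span of the lowest degree terms of its elements. For the image of $\widehat\mu$, this span contains the image of $\mu$. It also contains $\Omega$ by Step 2, and $\Omega$ is not in the image of $\mu$ by Step 3. So multiplication by $\widehat\mu$ has strictly larger rank than multiplication by $\mu$. Ranks do not change under field extension, and $\dim H(D;\F_p)=2^b-2\operatorname{rank}D$. This proves the inequality in the theorem.

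By universal coefficients, the abelian groups $H(\widehat\mu;\Z)$ and $H(\mu;\Z)$ are not isomorphic either. By \eqref{eq_torsion}, the quotients of $\HMbar_*(Y,\frs_0;R)$ and of cup homology by $U-1$ are $H(\widehat\mu;R)$ and $H(\mu;R)$. So these two modules are not isomorphic for $R=\Z$ or $\F_p$.

Finally, \eqref{eq_chain} and the map $\tau$ identify the Morse index spectral sequence with that of $(R\otimes\Lambda,\widehat\mu)$ filtered by degree, up to signs and powers of $U$. If it collapsed at $E^4$, then the lowest degree term of every boundary would be a multiple of $\mu$. The same would hold after the flat extensions $\Z\to\mathcal O$ and $\F_p\to\F_{p^2}$. This contradicts Steps 2 and 3.
\end{proof}

\end{document}
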